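\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^3}
\newcommand{\SSS}{\mathbb S}
\newcommand{\Id}{\mathbb I}
\newcommand{\vr}{\varrho}
\newcommand{\brho}{\overline\varrho}
\newcommand{\DD}{\mathsf D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\sR}{\mathsf R}
\newcommand{\sP}{\mathsf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
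\newcommand{\tp}{^{\mathsf T}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{\lVert #1\rVert_\nu}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\weakstar}{\stackrel{*}{\rightharpoonup}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks[2]

\title{Global-in-time homogenization of layered compressible\\
two-fluid flows with different viscosities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two immiscible compressible fluids in the three-dimensional
torus, each with its own pressure law and its own shear and bulk
viscosities. Initially they are arranged in layers of vanishing
thickness, with a normal that may vary measurably in space. We prove
that finite-energy weak solutions remain layered on every time interval
and converge, along a subsequence, to a weak solution of a closed
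system of Baer--Nunziato type. Besides the volume fraction and the phase
densities, this system contains the normal to the layers, which is
rotated by the mean flow. The limiting stress is anisotropic, and the
volume fraction responds to the strain as well as to the pressure
difference. The adiabatic exponents are at least $9/5$. There is no
restriction on the size of the data or of the viscosity contrast, and no
periodicity of the layers or regularity of the limit is assumed.
\end{abstract}

\section{Introduction}

Can a fine mixture of two compressible fluids be averaged when their
viscosities differ? In one space dimension it can, and the result is a
one-velocity Baer--Nunziato system \cite{BH19,BBL}. In several
dimensions the derivations in \cite{Hil,BHu,BH15,BZ} use the same
constant viscosities for both fluids. There is a reason for this. With
a common viscous stress, the response of the mixture is governed by one
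scalar, the effective viscous flux, which is insensitive to the shape of
the phases. With different shear viscosities the shape matters. It is
carried by a velocity that is only known to belong to $L^2_tH^1_x$, and
it acts back on that velocity. One must therefore propagate geometric
information using nothing more than the energy bounds.

We do so for layered mixtures, the basic geometry in which the effective
law is explicit. To our knowledge this is the first global-in-time
derivation of an averaged model for a multidimensional compressible
two-fluid flow with different shear viscosities.

\subsection{The mesoscopic model and layered data}

Let $\T=\R^3/\mathbb Z^3$, $T>0$ and $Q_T=(0,T)\times\T$. The partial
densities $r,q\ge0$ and the velocity $u$ satisfy
\begin{equation}\label{eq:meso}
\left\{\begin{aligned}
&\partial_tr+\diver(ru)=0,\qquad \partial_tq+\diver(qu)=0,\qquad rq=0,\\
&\partial_t(\vr u)+\diver(\vr u\otimes u)+\nabla p(s,\vr)
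 =\diver\bigl(\SSS(s,\vr)\nabla u\bigr).
\end{aligned}\right.
\end{equation}
Here $\vr=r+q$, the label is $s=\mathbf 1_{\{r>0\}}$, and
$(\nabla u)_{ij}=\partial_ju_i$. For a pair of laws $f_\pm$ we write
$f(s,z)=sf_+(z)+(1-s)f_-(z)$. The pressures, their potentials and the
viscous stresses are
\begin{equation}\label{eq:laws}
p_\pm(z)=c_\pm z^{\gamma^\pm},\qquad H_\pm=\frac{p_\pm}{\gamma^\pm-1},
\qquad
\SSS_\pm(z)B=\mu_\pm(z)(B+B\tp)+\lambda_\pm(z)\tr B\,\Id ,
\end{equation}
with $c_\pm>0$ and $\gamma^\pm\ge9/5$. The functions
$\mu_\pm,\lambda_\pm$ are bounded and Lipschitz on $[0,\infty)$, and
\begin{gather}
\mu_\pm\ge\mu_0>0,\qquad 2\mu_\pm+3\lambda_\pm\ge0,\label{eq:coercive}\\
\mu_+(0)=\mu_-(0),\qquad\lambda_+(0)=\lambda_-(0).\label{eq:vacuum}
\end{gather}
Condition \eqref{eq:vacuum} says that the stress in a vacuum does not
depend on the label assigned to it. The two fluids may have unrelated
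constant viscosities above any prescribed positive density.

We fix profiles
\begin{equation}\label{eq:profiles}
\vr_\pm^0\in L^{\gamma^\pm}(\T),\qquad \vr^0_\pm>0\ \text{a.e.},\qquad
u^0\in L^6(\T;\R^3),
\end{equation}
take partitions $\chi_k:\T\to\{0,1\}$ with $\chi_k\weakstar\alpha^0$,
and prescribe
\begin{equation}\label{eq:data}
r_k^0=\chi_k\vr_+^0,\qquad q_k^0=(1-\chi_k)\vr_-^0,\qquad
m_k^0=(r_k^0+q_k^0)u^0 .
\end{equation}

The fraction $\alpha^0$ alone does not determine the limit. Let
$p_+=p_-$, $\vr_\pm^0=1$ and $u^0=\sin(2\pi x_3)e_1$. If $\chi_k$ does
not depend on $x_1$, there is a solution with $\vr=1$, $s=\chi_k$ and
$u=v(t,x_2,x_3)e_1$, where $\partial_tv=\diver(\mu(\chi_k,1)\nabla v)$.
For periodic layers of equal thickness the limit is
$v=e^{-4\pi^2\mu_{\rm eff}t}\sin(2\pi x_3)$. The coefficient
$\mu_{\rm eff}$ is the harmonic mean of $\mu_\pm(1)$ if the layers are
normal to $e_3$, and their arithmetic mean if they are normal to $e_2$.
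Both sequences have the same initial distribution of labels, densities
and velocities. An averaged model must thus contain a geometric unknown.

Our hypothesis is that $\chi_k$ oscillates in a single direction
$n^0(x)$ at each point; see Definition~\ref{def:layered}. For instance,
$\chi_k=X_k(\phi)$ is admissible for any $\phi\in C^2$ with
$\nabla\phi\ne0$ a.e.\ and any binary functions $X_k$.

\subsection{The macroscopic system and the main result}

The limiting unknowns are the volume fraction $\alpha$, the partial
densities $R,Q$, the velocity $U$, and the projection $N=n\otimes n$
onto the unit normal $n$. Put $\Pi=\Id-N$, $\brho=R+Q$, and
\[
\vr_+=R/\alpha,\qquad \vr_-=Q/(1-\alpha),
\]
with the value $0$ when the denominator vanishes. In the following
formulas $p_\pm,\mu_\pm,\lambda_\pm,\SSS_\pm$ are evaluated at
$\vr_\pm$. Each phase has its own velocity gradient and stress,
\begin{equation}\label{eq:phases}
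A_+=\nabla U+(1-\alpha)\,a\otimes n,\qquad
A_-=\nabla U-\alpha\,a\otimes n,\qquad
\sigma_\pm=\SSS_\pm A_\pm-p_\pm\Id .
\end{equation}
The vector $a$ is determined by continuity of the traction,
$\sigma_+n=\sigma_-n$. With $\jump f=f_+-f_-$,
$f^*=(1-\alpha)f_++\alpha f_-$ and $DU=\frac12(\nabla U+\nabla U\tp)$,
this linear equation gives
\begin{equation}\label{eq:a}
a=\frac{\jump p-2\jump\mu\,n\cdot DUn-\jump\lambda\diver U}
        {2\mu^*+\lambda^*}\;n-\frac{2\jump\mu}{\mu^*}\,\Pi\,DUn .
\end{equation}
The macroscopic system is
\begin{equation}\label{eq:macro}
\left\{\begin{aligned}
&\partial_tR+\diver(RU)=0,\qquad \partial_tQ+\diver(QU)=0,\\
&\partial_t\alpha+U\cdot\nabla\alpha=\omega,\\
&\partial_tN+U\cdot\nabla N=-\Pi\,\nabla U\tp N-N\,\nabla U\,\Pi,\\
&\partial_t(\brho U)+\diver(\brho U\otimes U)=\diver\Sigma,
\end{aligned}\right.
\end{equation}
with
\begin{equation}\label{eq:closure}
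\omega=\alpha(1-\alpha)\,a\cdot n,\qquad
\Sigma=\alpha\sigma_++(1-\alpha)\sigma_- .
\end{equation}
These quantities do not depend on the sign of $n$. The equation for $N$
is the usual law for the normal to a material surface.

When $\SSS_+=\SSS_-$ is constant, $N$ drops out of $\omega$ and $\Sigma$,
and $\omega=\alpha(1-\alpha)\jump p/(2\mu+\lambda)$, as in \cite{BZ}.
For motions that are one-dimensional along $n$ we recover the law of
\cite{BH19,BBL}. In general, shear across the layers sees the harmonic
mean of $\mu_\pm$, and shear within their plane sees the arithmetic
mean.

Theorem~\ref{thm:main} states that any sequence of finite-energy weak
solutions of \eqref{eq:meso} with layered data has a subsequence
converging to a weak solution of \eqref{eq:macro}.
Theorem~\ref{thm:existence} shows that such sequences exist.

\subsection{Background and outline of the proof}

The one-dimensional theory goes back to Bakhvalov and Eglit \cite{BE},
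Serre \cite{Ser}, and Amosov and Zlotnik \cite{AZ}. Bresch and
Hillairet \cite{BH19} treated density-dependent viscosities, and Bresch,
Burtea and Lagouti\`ere \cite{BBL} used a color function to give each
fluid its own constitutive laws. Heat conduction was recently included
by Gonin-Joubert \cite{GJ}. In several dimensions, with constant
viscosities, Hillairet \cite{Hil} found the equation for the Young
measure of the density. Its reduction to a multi-fluid system was
justified in \cite{BHu,BH15} for solutions of intermediate regularity.

The closest earlier work is that of Burtea and Zatorska \cite{BZ}. They
obtain the Baer--Nunziato system \cite{BN} globally in time from the
weak solutions of Wen \cite{Wen}, for arbitrary partitions and a common
viscous stress. We take our main idea from them. One keeps the
transported label in the Young measure, uses the effective viscous flux
conditionally on the label, and compares a convex function of the
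density with its value at the mean density \emph{of each phase}. In this
way the label may oscillate while oscillations inside a phase are ruled
out.

The algebraic law \eqref{eq:phases}--\eqref{eq:a} is the classical
formula for a laminate \cite{Bac,Tar09}. Models that couple it to a
rotating normal are used for folding rocks \cite{MDMH}. What has to be
proved is that the law remains applicable at positive times. This takes
three steps.

\begin{enumerate}
\item \emph{More labels.} We put into the Young measure a whole algebra
of sequences with bounded material derivative. This algebra is stable
under truncated second-order Riesz transforms. Using all its elements as
test functions turns the scalar flux identity of Lions \cite{Li2} into a
complete equilibrium equation for the oscillating stress. The formalism
resembles two-scale convergence \cite{Ngu,All} and stochastic
homogenization \cite{JKO}, but no microscopic scale is specified.

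\item \emph{A defect for the direction.} Let $M$ be the second moment of
the H-measure \cite{Tar90,Ger} of the label. Then $\delta=M:\Pi$
measures oscillations along the layers. We derive an exact evolution
equation for $M$. The dangerous term in it cancels against the rotation
of $n$. This is a weak counterpart of the tangential estimates for
vortex patches \cite{Che}.

\item \emph{One inequality for two defects.} With different viscosities
the phasewise flux term of \cite{BZ} has no sign. We bound its bad part
by $\delta$ and by the phasewise defect $\cE$ of the pressure potential.
The sum $\delta+\cE$ then satisfies Gronwall's inequality along almost
every trajectory. The pressure potential was used as a defect for
anisotropic Stokes flows in \cite{BB}, and Gronwall arguments along
rough flows appear in \cite{LM}.
\end{enumerate}

\paragraph{Organization of the paper.}
The definitions and theorems are in Section~\ref{sec:def}.
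Section~\ref{sec:prelim} constructs the Young measure and proves the
equilibrium equation. In Section~\ref{sec:ident} we show that both
defects vanish and identify the limit. Section~\ref{sec:energy} treats
the energy, and Section~\ref{sec:exist} constructs the mesoscopic
solutions.

\section{Definitions and main result}\label{sec:def}

We write $L^b_tL^\ell_x$ for $L^b(0,T;L^\ell(\T))$. The operator
$\Delta^{-1}$ acts on the mean-free part of a function,
$\cR_{ij}=\partial_i\partial_j\Delta^{-1}$, and
$\cP=\nabla\Delta^{-1}\diver$. For a velocity $u$ we set
\[
\DD_uy=\partial_ty+\diver(yu),\qquad \dot y=\DD_uy-y\diver u .
\]
The statement ``$\DD_uy=f$ with datum $y^0$'' means that
\[
\int_{Q_T}\bigl[y(\partial_t\psi+u\cdot\nabla\psi)+f\psi\bigr]
+\int_{\T}y^0\psi(0)=0
\qquad\text{for all }\psi\in C_c^\infty([0,T)\times\T).
\]

\subsection{Weak solutions to the mesoscopic system}

\begin{definition}\label{def:meso}
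A triple $(r,q,u)$ is a \emph{weak solution} of \eqref{eq:meso} if
$r,q\in L^2(Q_T)$ are nonnegative, $rq=0$, $u\in L^2_tH^1_x$, and the
following hold.
\begin{enumerate}[label=(\alph*)]
\item $\DD_ur=\DD_uq=0$ with data $r^0,q^0$.
\item For all $\phi\in C_c^\infty([0,T)\times\T;\R^3)$,
\begin{equation}\label{eq:mom}
\int_{Q_T}\Bigl[\vr u\cdot\partial_t\phi
+\bigl(\vr u\otimes u+p(s,\vr)\Id-\SSS(s,\vr)\nabla u\bigr):\nabla\phi\Bigr]
+\int_{\T}m^0\cdot\phi(0)=0 .
\end{equation}
\item With $E=\int_{\T}[\frac12\vr|u|^2+H(s,\vr)]$ and $E^0$ its value
at the data, for a.e.\ $t$,
\begin{equation}\label{eq:en}
E(t)+\int_0^t\!\!\int_{\T}\SSS(s,\vr)\nabla u:\nabla u\le E^0 .
\end{equation}
\end{enumerate}
We speak of an \emph{$\eps$-solution} if the left-hand side of
\eqref{eq:mom} is only bounded in absolute value by
$\eps(\|\diver\phi\|_{L^\infty(Q_T)}+\|\nabla\phi\|_{L^2(Q_T)})$, and
\eqref{eq:en} holds with $E^0+\eps$.
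\end{definition}

\subsection{Layered partitions}

Let $N^0$ be a measurable field of orthogonal projections of rank one.

\begin{definition}\label{def:layered}
The partitions $\chi_k$ are \emph{layered with limit $(\alpha^0,N^0)$}
if $\chi_k\weakstar\alpha^0$ in $L^\infty(\T)$ and
\begin{equation}\label{eq:layered}
\nabla^2\Delta^{-1}(\chi_k-\alpha^0)-(\chi_k-\alpha^0)N^0\longrightarrow0
\quad\text{in }L^2(\T).
\end{equation}
\end{definition}

\begin{lemma}\label{lem:examples}
\textup{(i)} Let $\chi_k\weakstar\alpha^0$. Suppose that countably many
$C^1$ vector fields $\tau$ span $\ker N^0(x)$ at almost every $x$ and
satisfy $\tau\cdot\nabla\chi_k=0$ for all $k$. Then \eqref{eq:layered}
holds.

\textup{(ii)} Every measurable pair $(\alpha^0,N^0)$ with
$0\le\alpha^0\le1$ is the limit of layered partitions.
\end{lemma}

\begin{proof}
(i) Put $f_k=\chi_k-\alpha^0$ and $Z_k=\nabla^2\Delta^{-1}f_k$. Since
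$\diver(f_k\tau)=f_k\diver\tau\to0$ in $H^{-1}$, we have
$\cP(f_k\tau)\to0$ in $L^2$. The commutator of $\cR_{ij}$ with a $C^1$
function is compact on $L^2$, so $Z_k\tau\to0$. Hence $Z_k(\Id-N^0)\to0$
in measure, and in $L^2$ because $Z_k$ is bounded in $L^4$. As $Z_k$ is
symmetric with trace $f_k-\int f_k$, \eqref{eq:layered} follows.

(ii) If $\alpha^0$ and $n^0$ are constant on the cubes of a grid, let
$\chi_k=1$ where the fractional part of $k\,n^0\cdot x$ is less than
$\alpha^0$. Then apply (i) to tangent fields supported in the open
cubes. The expression in \eqref{eq:layered} is Lipschitz in
$(\alpha^0,N^0)$ for the $L^2$ norm, so the general case follows by
approximation and a diagonal argument.
\end{proof}

The example $\chi_k=X_k(\phi)$ is covered by (i), with
$\tau=\nabla\phi\times e_i$.

\subsection{The main result}

The normal has no meaning where a phase is absent. We therefore weight
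its equation by $\kappa=RQ/\brho$, with $\kappa=0$ where $\brho=0$. The
macroscopic data are $\alpha^0$, $N^0$, $R^0=\alpha^0\vr_+^0$,
$Q^0=(1-\alpha^0)\vr_-^0$ and $(R^0+Q^0)u^0$. The energy and the
dissipation are
\[
\begin{gathered}
\overline E=\int_{\T}\Bigl[\tfrac12\brho|U|^2+\alpha H_+(\vr_+)
+(1-\alpha)H_-(\vr_-)\Bigr],\\
\mathfrak D=\alpha\,\SSS_+A_+:A_++(1-\alpha)\,\SSS_-A_-:A_- .
\end{gathered}
\]

\begin{definition}\label{def:macro}
We call $(\alpha,R,Q,N,U)$ a \emph{weak solution} of \eqref{eq:macro} if
the following hold.
\begin{enumerate}[label=(\alph*)]
\item $0\le\alpha\le1$; $R,Q\in L^2(Q_T)$ are nonnegative and vanish on
$\{\alpha=0\}$ and $\{\alpha=1\}$, respectively; $N$ is a measurable
field of rank-one orthogonal projections; $U\in L^2_tH^1_x$; and
$\omega,\Sigma\in L^1(Q_T)$.
\item With the data above, $\DD_UR=\DD_UQ=0$,
$\DD_U\alpha=\alpha\diver U+\omega$, and
\begin{equation}\label{eq:weakN}
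\DD_U(\kappa N)=-\kappa\bigl(\Pi\,\nabla U\tp N+N\,\nabla U\,\Pi\bigr).
\end{equation}
\item Identity \eqref{eq:mom} holds for $(\brho,U)$, with $\Sigma$ in
place of $\SSS\nabla u-p\Id$.
\item $\overline E(t)+\int_0^t\!\int_{\T}\mathfrak D\le\overline E{}^0$
for a.e.\ $t$.
\end{enumerate}
\end{definition}

\begin{theorem}[Convergence]\label{thm:main}
Assume \eqref{eq:laws}--\eqref{eq:profiles}, and let $\chi_k$ be layered
with limit $(\alpha^0,N^0)$. Let $(r_k,q_k,u_k)$ be any weak solutions of
\eqref{eq:meso} with the data \eqref{eq:data}. Then there is a weak
solution $(\alpha,R,Q,N,U)$ of \eqref{eq:macro} such that, along a
subsequence,
\[
\begin{aligned}
s_k&\weakstar\alpha&&\text{in }L^\infty(Q_T),\\
(r_k,q_k)&\to(R,Q)&&\text{in }C_{\rm weak}([0,T];L^{\gamma^+}\times L^{\gamma^-}),\\
u_k&\rightharpoonup U&&\text{in }L^2_tH^1_x,\\
\SSS(s_k,\vr_k)\nabla u_k-p(s_k,\vr_k)\Id&\rightharpoonup\Sigma
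&&\text{in }L^1(Q_T).
\end{aligned}
\]
The two-state structure and the layering both persist:
\begin{align}
\vr_k-s_k\vr_+-(1-s_k)\vr_-&\to0\quad\text{in measure on }Q_T,
\label{eq:twostate}\\
\nabla^2\Delta^{-1}(s_k-\alpha)-(s_k-\alpha)N&\to0
\quad\text{in }L^2(\{\brho>0\}).\label{eq:persist}
\end{align}
The same holds for $\eps_k$-solutions with $\eps_k\to0$, whose data are
formed with positive profiles $\vr^0_{\pm,k}\to\vr^0_\pm$ in
$L^{\gamma^\pm}$.
\end{theorem}

\begin{theorem}[Existence]\label{thm:existence}
Assume \eqref{eq:laws}--\eqref{eq:profiles}. For every measurable binary
partition, \eqref{eq:meso} has a weak solution with the data
\eqref{eq:data}. Consequently \eqref{eq:macro} has a weak solution for
every measurable pair $(\alpha^0,N^0)$ with $0\le\alpha^0\le1$.
\end{theorem}

\begin{remark}
In the proof of Theorem~\ref{thm:main}, condition \eqref{eq:vacuum} is
used only on the set $\{\brho=0\}$. Without it, for instance for two
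different constant viscosities, the limiting stress and source are still
given by \eqref{eq:closure} almost everywhere on $\{\brho>0\}$. We do not
treat boundaries or partitions that are not layered, and we make no
claim of uniqueness.
\end{remark}

\section{Proof of Theorem \ref{thm:main}: preliminaries}\label{sec:prelim}

We work with $\eps_k$-solutions and pass to subsequences without
relabeling. We abbreviate $\DD_k=\DD_{u_k}$, $p_k=p(s_k,\vr_k)$,
$\SSS_k=\SSS(s_k,\vr_k)$ and $m_k=\vr_ku_k$.

\subsection{Renormalization and uniform estimates}

We use the commutator lemma of DiPerna and Lions \cite{DL},
\cite[Lemma~2.3]{Li1}, in the following form.

\begin{lemma}\label{lem:DL}
Let $u\in L^2_tH^1_x$, and let $y\in L^2(Q_T;\R^d)$ satisfy
$\DD_uy=f\in L^1(Q_T)$ with datum $y^0\in L^1$. The spatial
mollifications $y_\eta$ satisfy
$\partial_ty_\eta+u\cdot\nabla y_\eta\to\dot y$ in $L^1(Q_T)$. The
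convergence holds in $L^2(Q_T)$ if $y\in L^\infty$ and $f\in L^2$. For
$b\in C^1$ with bounded gradient,
\[
\DD_ub(y)=\nabla b(y)\cdot\dot y+b(y)\diver u\quad\text{with datum }b(y^0).
\]
This also holds for polynomials $b$ when $y,y^0$ belong to every
$L^\ell$, $\ell<\infty$, and $f\in L^\ell$ for some $\ell>1$.
\end{lemma}

Taking $b(r)=r/(r+\eta)$ and letting $\eta\to0$, we get
\begin{equation}\label{eq:label}
\DD_ks_k=s_k\diver u_k\quad\text{with datum }\chi_k .
\end{equation}

The initial energy is affine in $\chi_k$, with coefficients converging
in $L^1$, so $E_k^0\to\overline E{}^0$. By \eqref{eq:coercive} and
integration by parts, the dissipation controls
$\mu_0\int|\nabla u_k|^2$. The total mass is bounded below, so the
kinetic energy controls the mean of $u_k$. We obtain uniform bounds for
\begin{equation}\label{eq:bounds}
\begin{gathered}
p_k\in L^\infty_tL^1_x,\qquad \vr_k\in L^\infty_tL^{9/5}_x,\qquad
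u_k\in L^2_tH^1_x,\\
m_k\in L^\infty_tL^{9/7}_x\cap L^2_tL^{18/13}_x,\qquad
m_k\otimes u_k\in L^1_tL^{9/8}_x .
\end{gathered}
\end{equation}
By mollification, the momentum equation and its error bound therefore
extend to all $\phi$ with compact support in time in $(0,T)$ and
\begin{equation}\label{eq:tests}
\phi\in L^\infty_tW^{1,9}_x,\qquad \diver\phi\in L^\infty(Q_T),\qquad
\partial_t\phi\in L^2_tL^{18/5}_x .
\end{equation}

\begin{lemma}\label{lem:pressure}
The sequence $p_k$ is equi-integrable in $Q_T$. More precisely,
\begin{equation}\label{eq:pest}
\limsup_k\int_{Q_T}p_k\min\{p_k,j\}^{1/9}\le C\qquad\text{for all }j\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $h=(1+jp_k/(j+p_k))^{1/9}$. Lemma~\ref{lem:DL}, applied to
$(r_k,q_k)$, gives $|\DD_kh|\le Ch|\diver u_k|$. Thus $h$ is bounded in
$L^\infty_tL^9_x$, $hu_k$ in $L^2_tL^{18/5}_x$, and $\DD_kh$ in
$L^2_tL^{18/11}_x$, uniformly in $j$ and $k$. Hence
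$\phi=\nabla\Delta^{-1}h$ is bounded in $L^\infty_tW^{1,9}_x$, and
$\partial_t\phi=\nabla\Delta^{-1}\DD_kh-\cP(hu_k)$ in
$L^2_tL^{18/5}_x$. Test with $\eta(t)\phi$, where $\eta\uparrow1$ and
$\|\eta'\|_{L^1}\le2$. By \eqref{eq:bounds},
$\int_{Q_T}p_kh\le C+C\eps_kj^{1/9}$.
\end{proof}

Let $u_k\rightharpoonup U$ in $L^2_tH^1_x$. We will often use the
following standard consequence of the Arzel\`a--Ascoli theorem. Suppose
that $y_k$ is bounded in $L^\infty_tL^{9/5}_x$ and $\DD_ky_k$ in
$L^2_tL^\ell_x$ for some $\ell>1$. Then, along a subsequence,
\begin{equation}\label{eq:limittransport}
y_k\to y\ \text{in }C_{\rm weak}([0,T];L^{9/5}),\qquad
y_ku_k\rightharpoonup yU,\qquad \DD_ky_k\rightharpoonup\DD_Uy,
\end{equation}
and the datum of $y$ is the weak limit of the data. In particular
$r_k,q_k,s_k$ have limits $R,Q,\alpha$, and $\DD_UR=\DD_UQ=0$.

The derivatives $\partial_tm_k$ are bounded measures in time with values
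in $H^{-3}$. Since $W^{1,\ell}$ is compactly embedded in $L^{9/2}$ for
$\ell>9/5$, the Aubin--Lions lemma yields
\begin{equation}\label{eq:mstrong}
m_k\to\brho U\quad\text{in }L^2\bigl(0,T;(W^{1,\ell})^*\bigr),
\qquad 9/5<\ell\le2 .
\end{equation}
Therefore $m_k\otimes u_k\to\brho U\otimes U$ in distributions. The
momentum equation passes to the limit, with the weak limit of
$\SSS_k\nabla u_k-p_k\Id$ as its stress.

\subsection{Slow sequences}

A sequence $h=(h_k)$ is called \emph{slow} if it is bounded in
$L^\infty(Q_T)$ and $\DD_kh_k$ is bounded in $L^2_tL^\ell_x$ for every
$\ell<2$. Examples are $s_k$, $\vr_k/(1+\vr_k)$, and any fixed smooth
function. By Lemma~\ref{lem:DL}, slow sequences form an algebra. The
next lemma is an explicit form of a Calder\'on commutator estimate. We
will need the formula as well as the bound.

\begin{lemma}\label{lem:comm}
Let $h$ be slow, $\tau\in\R^3$, $z_k=\tau\cdot\nabla\Delta^{-1}h_k$ and
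$V_k=\nabla z_k$. Then
\begin{equation}\label{eq:comm}
\nabla\dot z_k=\cP W_k,\qquad \dot V_k=\cP W_k-\nabla u_k\tp V_k,
\end{equation}
where
\begin{equation}\label{eq:W}
W_k=(\DD_kh_k)\tau-h_k\nabla u_k\,\tau
+\bigl(\nabla u_k+\nabla u_k\tp-\diver u_k\,\Id\bigr)V_k .
\end{equation}
For every $\ell<2$, the sequence $\dot z_k$ is bounded in
$L^2_tW^{1,\ell}_x$ and $\dot V_k$ in $L^2_tL^\ell_x$. The sequences
$L\tanh(\cR_{ij}h_k/L)$, $L>0$, are slow.
\end{lemma}

\begin{proof}
We drop $k$, sum over repeated indices, and write
$\partial_\tau=\tau\cdot\nabla$. From
$\partial_tz=\partial_\tau\Delta^{-1}(\DD_uh-\diver(hu))$ we get
\[
\Delta\dot z=\partial_\tau\DD_uh-\partial_\tau\diver(hu)+\Delta(u\cdot V).
\]
Suppose first that $h$ and $u$ are smooth in space. Since
$\partial_\tau h=\diver V$ and $\partial_iV_j=\partial_jV_i$,
\begin{align*}
\Delta(u\cdot V)-\partial_\tau\diver(hu)
&=\partial_i\bigl(V_j\partial_iu_j+u_j\partial_jV_i-u_i\partial_jV_j
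  -h\,\partial_\tau u_i\bigr)\\
&=\partial_i\bigl(V_j\partial_iu_j+V_j\partial_ju_i-V_i\diver u
  -h\,\partial_\tau u_i\bigr).
\end{align*}
In the second line we used $\partial_i\partial_j(u_jV_i-u_iV_j)=0$. The
first and last expressions depend continuously, as distributions, on
$(u,h)\in H^1\times L^4$. So the identity holds in general, and
$\Delta\dot z=\diver W$. Likewise
$\nabla(u\cdot V)=\nabla u\tp V+\diver(V\otimes u)-V\diver u$, which
gives the second formula in \eqref{eq:comm}. The bounds follow because
$V$ is bounded in $L^\infty_tL^\ell_x$ for all $\ell<\infty$. The last
assertion follows from Lemma~\ref{lem:DL}.
\end{proof}

\subsection{The joint Young measure}\label{sec:young}

Choose a countable family $\fS$ of slow sequences with two properties.
It contains $s_k$, $\vr_k/(1+\vr_k)$, and a uniformly dense set of
smooth functions on $\overline{Q_T}$. It is stable under products,
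rational linear combinations, and the maps
$h\mapsto L\tanh(\cR_{ij}h/L)$, $L\in\mathbb N$. Along a subsequence,
$\fS$ generates a joint Young measure $\nu_{t,x}$ on a countable product
$K$ of compact intervals.

Equip $Y=Q_T\times K$ with the measure $dt\,dx\,d\nu_{t,x}$, and write
\[
\av f=\int_Kf\,d\nu_{t,x},\qquad \nn f=\av{|f|^2}^{1/2} .
\]
These are functions of $(t,x)$. Each $h\in\fS$ is identified with the
corresponding coordinate function on $Y$. By the Stone--Weierstrass
theorem, $\fS$ is dense in $L^\ell(Y)$ for $\ell<\infty$.

We say that $f_k\to f$ \emph{weakly on $Y$} if
$\int_{Q_T}f_kh_k\to\int_Yfh$ for all $h\in\fS$. We say that $f_k\to f$
\emph{strongly in $L^\ell(Y)$} if for every $\eta>0$ some $h\in\fS$
satisfies
\[
\limsup_k\|f_k-h_k\|_{L^\ell(Q_T)}+\|f-h\|_{L^\ell(Y)}<\eta .
\]
The following facts are direct consequences of density and H\"older's
inequality. The exponents are finite.
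\begin{itemize}
\item A bounded sequence in $L^\ell(Q_T)$, $\ell>1$, has a subsequence
converging weakly on $Y$ to some $f\in L^\ell(Y)$. Its ordinary weak
limit is $\av f$.
\item Strong convergence implies convergence of norms. Fixed functions in
$L^\ell(Q_T)$, and continuous functions of finitely many elements of
$\fS$, converge strongly. So do products of strongly convergent
sequences, with the exponent given by H\"older's inequality.
\item If $f_k\to f$ weakly on $Y$ and is bounded in $L^\ell$, and
$g_k\to g$ strongly in $L^{\ell'}(Y)$, then $f_kg_k\to fg$ weakly on $Y$.
\end{itemize}

On $Y$ we have a label $s\in\{0,1\}$ and a density $\vr$, which is finite
almost everywhere by \eqref{eq:bounds}. From now on $p,H,\SSS$ denote the
functions $p(s,\vr),H(s,\vr),\SSS(s,\vr)$ on $Y$. By truncation and
Lemma~\ref{lem:pressure}, $\SSS_k\to\SSS$ strongly in every $L^\ell(Y)$,
and $p_k\to p$ strongly in $L^1(Y)$. Estimate \eqref{eq:pest} gives
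$p\in L^{10/9}(Y)$, hence $\vr\in L^2(Y)$. Thus
\begin{equation}\label{eq:means}
\alpha=\av s,\qquad R=\av{s\vr}\in L^2(Q_T),\qquad
Q=\av{(1-s)\vr}\in L^2(Q_T).
\end{equation}
Let $G\in L^2(Y;\R^{3\times3})$ be the weak limit of $\nabla u_k$ on $Y$.
Then $\av G=\nabla U$, and the weak limit of the stress is $\av\sigma$,
where
\[
\sigma=\SSS G-p\Id .
\]
From \eqref{eq:label} we obtain
\begin{equation}\label{eq:alpha}
\DD_U\alpha=\av{s\tr G}\quad\text{with datum }\alpha^0 .
\end{equation}

\begin{lemma}\label{lem:riesz}
There are operators $\sR_{ij}=\sR_{ji}$, bounded on $L^\ell(Y)$ for
$1<\ell<\infty$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $f_k$ is bounded in $L^\ell$ and tends to $f$ strongly,
respectively weakly, then $\cR_{ij}f_k\to\cR_{ij}\av f+\sR_{ij}f$ in the
same sense.
\item $\sR_{ij}$ commutes with multiplication by functions in
$L^\infty(Q_T)$, annihilates functions of $(t,x)$, and satisfies
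$\av{\sR_{ij}f}=0$ and $\av{g\,\sR_{ij}f}=\av{f\,\sR_{ij}g}$.
\item $\sR_{ij}\sR_{lm}$ is symmetric in its four indices, and
$\sum_i\sR_{ii}f=f-\av f$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $h\in\fS$, the sequence $\cR_{ij}h_k$ is bounded in every $L^\ell$.
It is therefore approximated in every $L^\ell$, uniformly in $k$, by
$L\tanh(\cR_{ij}h_k/L)\in\fS$. So it has a strong limit
$\widehat\cR_{ij}h$. The operator $\widehat\cR_{ij}$ inherits from
$\cR_{ij}$ its $L^\ell$ bounds, its self-adjointness and the symmetry of
products. It coincides with $\cR_{ij}$ on functions of $(t,x)$, and it
commutes with $\av\cdot$. Put $\sR_{ij}f=\widehat\cR_{ij}(f-\av f)$.
Then (i) holds for strong convergence by density, and for weak
convergence by duality.

For $h\in\fS$, \eqref{eq:limittransport} shows that
$h_k(t)-\av h(t)\rightharpoonup0$ for each $t$. Hence its spatial mean
tends to zero, which gives the trace identity in (iii). For smooth
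$\varphi$, the commutator $[\cR_{ij},\varphi(t)]$ is compact on
$L^2(\T)$. By dominated convergence,
$[\cR_{ij},\varphi](h_k-\av h)\to0$ in $L^2(Q_T)$. So $\sR_{ij}$ commutes
with $\varphi$, and by approximation with every
$\varphi\in L^\infty(Q_T)$. Self-adjointness, localized by such
$\varphi$, gives the last identity in (ii).
\end{proof}

The operator $(\sP f)_i=\sum_j\sR_{ij}f_j$ is an orthogonal projection.
We call a vector field $f\in L^2(Y)$ \emph{potential} if $\sP f=f$, and a
matrix field potential if its rows are. Potential fields have zero
average. Since the rows of $\nabla u_k$ are fixed by $\cP$, the field
$G-\nabla U$ is potential. By (iii), potential vector fields $f,g$
satisfy
\begin{equation}\label{eq:divcurl}
\av{f_ig_j}=\av{f_jg_i}.
\end{equation}
For a potential matrix field $B$ it follows that
$\av{B:B\tp}=\av{(\tr B)^2}$. Together with \eqref{eq:coercive} this
gives Korn's inequality,
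\begin{equation}\label{eq:korn}
\av{\SSS B:B}\ge2\mu_0\bigl\langle\,
|\tfrac12(B+B\tp)|^2-\tfrac13(\tr B)^2\bigr\rangle\ge\mu_0\nn B^2 .
\end{equation}

\subsection{The effective viscous flux}

\begin{proposition}\label{prop:flux}
We have $p-\av p\in L^2(Y)$. For every potential $B\in L^2(Y)$,
\begin{equation}\label{eq:equilibrium}
\av{\sigma:B}=0\quad\text{a.e. in }Q_T .
\end{equation}
\end{proposition}

\begin{proof}
Let $h_k$ be an element of $\fS$ multiplied by a function in
$C_c^\infty(0,T)$. We use the test functions
\[
\phi_k=\nabla\Delta^{-1}h_k\qquad\text{and}\qquad
\phi_k=(e_i\partial_j-e_j\partial_i)\Delta^{-1}h_k .
\]
Both satisfy \eqref{eq:tests} uniformly, and the second is solenoidal.
They converge strongly in $L^2(Q_T)$ to the fields $\phi$ formed with
$\av h$. By Lemma~\ref{lem:comm}, $\dot\phi_k$ is bounded in
$L^2_tW^{1,\ell}_x$ for $\ell<2$, and its weak limit is
$\partial_t\phi+U\cdot\nabla\phi$. By \eqref{eq:mstrong}, the inertial
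term $\int m_k\cdot\dot\phi_k$ tends to
$\int\brho U\cdot(\partial_t\phi+U\cdot\nabla\phi)$.

Pass to the limit in the remaining terms by Lemma~\ref{lem:riesz}, and
subtract the limiting momentum equation tested with $\phi$. With
$S=\SSS G\in L^2(Y)$ and summation over repeated indices, we find
\[
\int_Y(p-\av p)h=\int_YS_{il}\,\sR_{il}h,\qquad
\int_Y\bigl(S_{il}\,\sR_{lj}h-S_{jl}\,\sR_{li}h\bigr)=0 .
\]
Such functions $h$ are dense in $L^{10}(Y)$. The first identity
therefore gives $p-\av p=\sR_{il}S_{il}\in L^2(Y)$.

Let $C_{ij}=\sR_{jl}S_{il}-\sR_{ij}(p-\av p)$. This is the row-wise
projection of $\sigma-\av\sigma$ by $\sP$. The two identities say that
$C$ is trace-free and symmetric. Since $C$ is potential,
$\nn C^2=\av{C:C\tp}=\av{(\tr C)^2}=0$. This proves
\eqref{eq:equilibrium}.
\end{proof}

\subsection{Trajectories of the limiting velocity}

The density $\brho$ is a weakly continuous nonnegative solution of the
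continuity equation, and $\brho|U|^2\in L^1(Q_T)$. The superposition
principle \cite[Theorem~8.2.1]{AGS} applies, after embedding $\T$ in
$\R^6$. It provides a finite measure on absolutely continuous curves
$X:[0,T]\to\T$ with $X'=U(t,X)$, whose marginal at each time $t$ is
$\brho(t)\,dx$. We call these curves \emph{trajectories}. A measurable
property holds a.e.\ on $\{\brho>0\}$ if and only if it holds at almost
every time along almost every trajectory.

\begin{lemma}\label{lem:traj}
Every function in $L^1(Q_T)$ is integrable along almost every trajectory.
If $y\in L^2(Q_T)$ and $\DD_Uy=f\in L^1(Q_T)$ with datum $y^0\in L^1$,
then along almost every trajectory
\begin{equation}\label{eq:traj}
y(t,X(t))=y^0(X(0))+\int_0^t(f-y\diver U)(t',X(t'))\,dt'
\quad\text{for a.e. }t .
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $y\in L^\infty$ and $f\in L^2$. Apply the chain rule to
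$y_\eta(t,X(t))$. Since $\brho\in L^2(Q_T)$, the $L^2$ convergence in
Lemma~\ref{lem:DL} implies convergence in $L^1(\brho\,dx\,dt)$. This gives
\eqref{eq:traj}.

In particular we may take $y=\brho/(1+\brho)$, for which
$\dot y=-y(1-y)\diver U$. As $\brho\diver U\in L^1(Q_T)$, solving this
equation shows that $\brho$ is essentially bounded along almost every
trajectory. Restrict the measure to the trajectories on which
$\brho\le L$. Its marginals are then at most $L\,dx$ for a.e.\ $t$. Both
assertions follow for these trajectories, the second from the $L^1$
convergence in Lemma~\ref{lem:DL}. Let $L\to\infty$.
\end{proof}

We identify $y(t,X(t))$ with the absolutely continuous right-hand side of
\eqref{eq:traj}. Along a trajectory, $R$ and $Q$ equal their initial
values times $\exp(-\int_0^t\diver U)$. So each of them is either
identically zero or bounded above and away from zero.

\section{Identification of the stress}\label{sec:ident}

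\subsection{Heuristic explanation}

This subsection is not used in the proof. Introduce
\begin{equation}\label{eq:ZM}
Z=(\sR_{ij}s)_{i,j},\qquad M=\av{Z^2}=\av{sZ}.
\end{equation}
The equality follows from Lemma~\ref{lem:riesz}. The matrix $M$ is
nonnegative, with trace $\alpha(1-\alpha)$. For perfect layers
$Z=(s-\alpha)N$, so that $M:\Pi=0$. If, in addition, the density takes
one value in each phase, then \eqref{eq:equilibrium} is solved by
$G=sA_++(1-s)A_-$.

A departure from this state creates an error in $G$. The error bends the
layers and compresses each phase unevenly, which feeds the departure. We
show that this feedback is at most linear, with a coefficient that is
integrable along trajectories. It therefore cannot start from zero.

\subsection{Distance to the laminate}

A point of $Q_T$ is called \emph{mixed} if $RQ>0$, and \emph{pure} if
exactly one of $R,Q$ is positive. Let $n$ be any unit vector,
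$N=n\otimes n$ and $\Pi=\Id-N$. At a mixed point we define $a$, $A_\pm$
and $\sigma_\pm$ by \eqref{eq:phases}--\eqref{eq:a}, and set
\[
\hat\vr=s\vr_++(1-s)\vr_-,\quad
(\hat p,\hat H,\hat\SSS)=(p,H,\SSS)(s,\hat\vr),\quad
A=\nabla U+(s-\alpha)a\otimes n,\quad \delta=M:\Pi .
\]
At a pure point we ignore the label. If, say, $R=0<Q$, we set
\[
\hat\vr=Q,\qquad(\hat p,\hat H,\hat\SSS)=(p_-,H_-,\SSS_-)(Q),\qquad
A=\nabla U,\qquad a=0,\qquad\delta=0 .
\]
There $s\vr=0$ almost surely, so $p=p_-(\vr)$ and $H=H_-(\vr)$. In both
cases put
\[
\cE=\av{H-\hat H},\qquad \pi=p-\hat p,\qquad F=G-A,\qquad
g=1+|\nabla U| .
\]
Since $\hat\vr$ is the mean of $\vr$ in each phase, $\cE$ is the average
of the nonnegative quantities
$H_\pm(\vr)-H_\pm(\hat\vr)-H_\pm'(\hat\vr)(\vr-\hat\vr)$. Where
$1/L\le\hat\vr\le L$, we therefore have
\begin{equation}\label{eq:elementary}
\begin{gathered}
|a|+|A|\le C_Lg,\qquad |\av{\pi\tr A}|\le C_Lg\,\cE,\\
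\nn{\SSS-\hat\SSS}^2\le C_L\bigl\langle\min\{1,|\vr-\hat\vr|^2\}\bigr\rangle
\le C_L\cE .
\end{gathered}
\end{equation}
The second bound uses $p_\pm=(\gamma^\pm-1)H_\pm$ and the fact that $A$
is constant in each phase. The third also holds at pure points, because
a particle with the other label has $\vr=0$.

\begin{lemma}\label{lem:cell}
At almost every mixed or pure point with $1/L\le\hat\vr\le L$, and for
every unit vector $n$,
\begin{equation}\label{eq:cell}
\av{\pi\tr F}\ge\frac{\mu_0}{4}\nn F^2-C_Lg^2(\delta+\cE).
\end{equation}
\end{lemma}

\begin{proof}
Both sides are continuous in $n$, so it is enough to treat a fixed $n$.
By Lemma~\ref{lem:riesz}(ii) we may restrict to a subset of $Q_T$ on
which $g$ and $\av p$ are bounded. Let $\Gamma$ denote any quantity of
the form $C_Lg(\delta+\cE)^{1/2}$. Split $F=F_1+F_2$, where
\[
F_1=G-\nabla U-a\otimes Zn,\qquad
F_2=a\otimes\bigl(Zn-(s-\alpha)n\bigr).
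\]
Since $Zn=\sP(sn)$, the field $F_1$ is potential. By \eqref{eq:ZM},
$\nn{Zn-(s-\alpha)n}^2=\tr M-n\cdot Mn$. Hence $\nn{F_2}\le\Gamma$.

Let $B$ be potential, and let $\hat\sigma=\hat\SSS A-\hat p\Id$. At a
pure point $\av{\hat\sigma:B}=0$. At a mixed point
$\hat\sigma=\sigma_-+s\jump\sigma$, and each row $J_i$ of $\jump\sigma$
is orthogonal to $n$. Thus $\nn{ZJ_i}^2=J_i\cdot MJ_i\le|J_i|^2\delta$,
and
\[
|\av{\hat\sigma:B}|=\Bigl|\sum_i\av{sJ_i\cdot B_i}\Bigr|
=\Bigl|\sum_i\av{ZJ_i\cdot B_i}\Bigr|\le\Gamma\nn B .
\]
Now $\sigma-\hat\sigma=\SSS F_1+\SSS F_2+(\SSS-\hat\SSS)A-\pi\Id$.
Proposition~\ref{prop:flux} and \eqref{eq:elementary} give
\begin{equation}\label{eq:error}
\bigl|\av{\SSS F_1:B}-\av{\pi\tr B}\bigr|\le\Gamma\nn B .
\end{equation}
Taking $B=F_1$ and using \eqref{eq:korn}, we obtain
\[
\av{\pi\tr F_1}\ge\mu_0\nn{F_1}^2-\Gamma\nn{F_1}.
\]
Next take $B=(\sR_{ij}\pi')_{i,j}$ with $\pi'=\pi-\av\pi$. This field is
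potential, $\tr B=\pi'$ and $\nn B=\nn{\pi'}$. So \eqref{eq:error} gives
$\nn{\pi'}\le C\nn{F_1}+\Gamma$. Since $\av{F_2}=0$,
\[
|\av{\pi\tr F_2}|=|\av{\pi'\tr F_2}|\le\Gamma(\nn{F_1}+\Gamma).
\]
Add the last two displays, and use Young's inequality together with
$\nn F^2\le2\nn{F_1}^2+2\nn{F_2}^2$.
\end{proof}

\subsection{The direction of the oscillations}

\begin{lemma}\label{lem:M}
For every $\tau\in\R^3$,
\begin{equation}\label{eq:M}
\DD_U(\tau\cdot M\tau)
=2\bigl\langle Z\tau\cdot(\tr G\,\Id-G)(s\tau-Z\tau)\bigr\rangle
+\bigl\langle|Z\tau|^2\tr G\bigr\rangle,
\end{equation}
and the datum of $M$ is $\alpha^0(1-\alpha^0)N^0$. Moreover, at almost
every point and for all unit vectors $\tau$,
\begin{equation}\label{eq:L4}
\av{|Z\tau|^4}\le C\av{|Z\tau|^2}.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:comm} to $h_k=s_k$. By Lemma~\ref{lem:riesz},
$V_k\to V=\overline V+Z\tau$ strongly in every $L^\ell(Y)$, where
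$\overline V=\av V$. Also $\dot V_k$ converges weakly on $Y$ to
\[
\Theta=\cP\av W+\sP W-G\tp V,\qquad
W=s\tr G\,\tau-sG\tau+(G+G\tp-\tr G\,\Id)V .
\]
Lemma~\ref{lem:DL} and \eqref{eq:limittransport} give
\[
\DD_U\av{|V|^2}=\av{2V\cdot\Theta+|V|^2\tr G},\qquad
\DD_U\overline V=\av{\Theta+V\tr G}.
\]
Renormalize the second equation by $|\overline V|^2$ and subtract it from
the first. Since $\av{|V|^2}-|\overline V|^2=\tau\cdot M\tau$, we get
\[
\DD_U(\tau\cdot M\tau)=2\av{Z\tau\cdot\Theta}+\av{|Z\tau|^2\tr G}.
\]
The field $Z\tau$ is potential. In $\av{Z\tau\cdot\Theta}$ we may
therefore replace $\Theta$ by
\[
W-G\tp V=(\tr G\,\Id-G)(s\tau-Z\tau-\overline V).
\]
The term containing $\overline V$ vanishes, because \eqref{eq:divcurl}
gives $\av{(Z\tau)_jG_{ii}}=\av{(Z\tau)_iG_{ij}}$ for all $i,j$. This
proves \eqref{eq:M}. The datum is the weak limit of
$|\nabla^2\Delta^{-1}(\chi_k-\alpha^0)\tau|^2$. By \eqref{eq:layered} it
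equals $\alpha^0(1-\alpha^0)\,\tau\cdot N^0\tau$.

For \eqref{eq:L4}, recall that $\cR_{ij}$ maps $L^\infty$ into BMO, and
that functions of zero mean satisfy
$\|f\|_{L^4}^2\le C\|f\|_{L^2}\|f\|_{\rm BMO}$ \cite{FS,KT}. For a
measurable set $O\subset Q_T$, let
$f_k=\nabla^2\Delta^{-1}(\mathbf 1_O(s_k-\alpha))\tau$. Then
$\int_{Q_T}|f_k|^4\le C\int_{Q_T}|f_k|^2$. By Lemma~\ref{lem:riesz},
$f_k\to\mathbf 1_OZ\tau$ strongly in $L^4(Y)$. As $O$ is arbitrary,
\eqref{eq:L4} holds for each fixed $\tau$, and by continuity for all
$\tau$ at once.
\end{proof}

Along a trajectory, define $n(t)=\xi(t)/|\xi(t)|$, where
$\xi'=-\nabla U(t,X(t))\tp\xi$ and $\xi(0)$ spans the range of
$N^0(X(0))$. Then
\begin{equation}\label{eq:Node}
N'=-\Pi\,\nabla U\tp N-N\,\nabla U\,\Pi .
\end{equation}
From now on $\delta$, $A$ and $F$ are formed with this vector $n(t)$.
Primes denote derivatives along the trajectory.

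\begin{lemma}\label{lem:delta}
Along almost every trajectory on which $RQ>0$, we have $\delta(0)=0$ and
\begin{equation}\label{eq:delta}
\delta'\le C(g+|A_+|+|A_-|)\,\delta+C\sqrt\delta\,\nn F .
\end{equation}
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:traj} and~\ref{lem:M} and polarization, $M$ is
absolutely continuous along the trajectory, and $\delta(0)=0$. At a given
time, let $\tau$ run over an orthonormal basis of $n^\perp$. Then
$\delta=\sum_\tau\nn{Z\tau}^2$ and
\[
\delta'=\sum_\tau\tau\cdot M'\tau+2\tr(MN\,\nabla U\,\Pi).
\]
Here $\tau\cdot M'\tau$ is the right-hand side of \eqref{eq:M} minus
$\tau\cdot M\tau\,\diver U$. Insert $G=A+F$.

By \eqref{eq:L4}, all terms containing $F$ are bounded by
\[
C\nn F\bigl(\nn{Z\tau}+\av{|Z\tau|^4}^{1/2}\bigr)\le C\nn F\sqrt\delta .
\]
The terms containing $A$ that are quadratic in $Z\tau$ are bounded by
$C(|A_+|+|A_-|)\delta$. For the remaining term, use $sA=sA_+$,
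$\av{sZ}=M$ and $A_+\tau=\nabla U\tau$:
\[
2\sum_\tau\av{Z\tau\cdot(\tr A\,\Id-A)s\tau}
=2\delta\tr A_+-2\tr(M\,\nabla U\,\Pi).
\]
The last trace is only of order $\sqrt\delta$. Added to the term
$2\tr(MN\,\nabla U\,\Pi)$, however, it gives
$-2\tr(\Pi M\Pi\,\nabla U)$. This is bounded by $C|\nabla U|\delta$,
because $\Pi M\Pi$ is nonnegative with trace $\delta$.
\end{proof}

\subsection{Vanishing of the two defects}

\begin{lemma}\label{lem:E}
Along almost every trajectory, $\hat\vr$ stays in an interval $[1/L,L]$
depending on the trajectory. The function $\cE$ is absolutely continuous,
$\cE(0)=0$, and
\begin{equation}\label{eq:E}
\cE'=-\av{\pi\tr G}-\cE\diver U .
\end{equation}
\end{lemma}

\begin{proof}
Let $p^j_\pm=\min\{p_\pm,j\}$ and
$H^j_\pm(z)=z\int_0^zp^j_\pm(y)y^{-2}\,dy$. These functions satisfy
$z(H^j_\pm)'-H^j_\pm=p^j_\pm$, $p^j_\pm\le CH^j_\pm$ and
$H^j_\pm\uparrow H_\pm$, and $H^j_\pm$ has a bounded derivative.
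Renormalize the equations for $r_k,q_k$ and pass to the limit. This
gives $\DD_U\av{H^j}=-\av{p^j\tr G}$, with datum
$\alpha^0H^j_+(\vr^0_+)+(1-\alpha^0)H^j_-(\vr^0_-)$. Since
$\av{H^j}\le C_j\brho\in L^2(Q_T)$, Lemma~\ref{lem:traj} yields
\begin{equation}\label{eq:Hj}
\av{H^j}'=-\av{p^j\tr G}-\av{H^j}\diver U .
\end{equation}

Truncation does not increase the variance, so
$\nn{p^j}\le C\av{H^j}+\nn{p-\av p}$. By Proposition~\ref{prop:flux} and
Lemma~\ref{lem:traj}, both $\nn G$ and $\nn{p-\av p}$ are square
integrable along almost every trajectory. Gronwall's lemma bounds
$\av{H^j}$ uniformly in $t$ and $j$. By dominated convergence, the
integrated form of \eqref{eq:Hj} then holds for $H$ and $p$, and $\av H$
is bounded along the trajectory.

On a pure trajectory $\hat\vr=\brho$ is bounded above and below. On a
mixed one, $\vr_+\ge R$, and Jensen's inequality gives
$R\vr_+^{\gamma^+-1}\le C\av H$. The same holds for $\vr_-$. This proves
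the first assertion. It also keeps $\alpha$ away from $0$ and $1$ on
mixed trajectories.

On such a trajectory $R'=-R\diver U$, and
$\alpha'=\av{s\tr G}-\alpha\diver U$ by \eqref{eq:alpha}. The chain rule
gives
\[
\bigl(\alpha H_+(\vr_+)\bigr)'
=-p_+(\vr_+)\av{s\tr G}-\alpha H_+(\vr_+)\diver U .
\]
Adding the analogous identity for the other phase, we find
\[
\av{\hat H}'=-\av{\hat p\tr G}-\av{\hat H}\diver U .
\]
On a pure trajectory this follows directly from
$\brho'=-\brho\diver U$. Subtracting it from the equation for $\av H$
gives \eqref{eq:E}. The initial values of $\av H$ and $\av{\hat H}$
agree. For pure trajectories this uses $\vr^0_\pm>0$, which forces
$\alpha^0(X(0))\in\{0,1\}$.
\end{proof}

\begin{proposition}\label{prop:zero}
Along almost every trajectory, $\delta=0$, $\cE=0$ and $\nn F=0$ at
almost every time.
\end{proposition}

\begin{proof}
Write $G=A+F$ in \eqref{eq:E}. By \eqref{eq:elementary} and
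Lemma~\ref{lem:cell},
\[
\cE'+\frac{\mu_0}4\nn F^2\le C_Lg^2(\delta+\cE).
\]
Add \eqref{eq:delta} if the trajectory is mixed; otherwise $\delta=0$.
Young's inequality gives
\[
(\delta+\cE)'+\frac{\mu_0}8\nn F^2\le C_Lg^2(\delta+\cE).
\]
The function $g^2$ is integrable along the trajectory by
Lemma~\ref{lem:traj}, and $\delta+\cE$ vanishes initially. Gronwall's
lemma concludes the proof.
\end{proof}

\subsection{The limiting stress, fraction and normal}

At mixed points $0<\alpha<1$. Define $N=M/\tr M$ there, and let $N$ be a
fixed rank-one projection elsewhere. Since $M\ge0$ and $\delta=0$, this
field coincides with $n(t)\otimes n(t)$ along almost every mixed
trajectory. In particular it is a rank-one projection almost everywhere.

The ratio $\kappa/\brho$ is constant along trajectories. Multiply
\eqref{eq:Node} by this ratio and by a test function, and integrate over
time and over all trajectories. The result is \eqref{eq:weakN}, with its
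datum.

We now claim that, almost everywhere on $Y$,
\begin{equation}\label{eq:structure}
\vr=s\vr_++(1-s)\vr_-,\qquad G=sA_++(1-s)A_- .
\end{equation}
At mixed points this follows from $\cE=0$, the strict convexity of
$H_\pm$, and $F=0$. At a pure point with $R=0$, we get $\vr=Q>0$ and
$G=\nabla U$ almost surely. Since $s\vr=0$, this forces $s=0$, so
$\alpha=0$ and \eqref{eq:structure} holds. The case $Q=0$ is symmetric.

It remains to consider $\{\brho=0\}$. There $\vr=0$ and $p=0$ almost
surely. By \eqref{eq:vacuum}, $\SSS$ is constant and $a=0$. Taking
$B=G-\nabla U$ in \eqref{eq:equilibrium} gives $\av{\SSS B:B}=0$. By
\eqref{eq:korn}, $G=\nabla U$. The claim is proved.

From \eqref{eq:structure} we read off
\[
\av\sigma=\Sigma,\qquad \av{s\tr G}=\alpha\diver U+\omega .
\]
This closes the momentum equation and \eqref{eq:alpha}, and shows that
$\Sigma,\omega\in L^1(Q_T)$. The first identity in \eqref{eq:structure}
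is \eqref{eq:twostate}. Finally,
\[
\nn{Z-(s-\alpha)N}^2=2M:\Pi=0\quad\text{a.e. on }\{\brho>0\}.
\]
Since $\nabla^2\Delta^{-1}(s_k-\alpha)\to Z$ strongly in $L^2(Y)$, this
is \eqref{eq:persist}.

\section{The energy inequality in the limit}\label{sec:energy}

Let $0\le\eta\in C_c^\infty(0,T)$ and $w(t)=\int_t^T\eta$. Integrating
\eqref{eq:en} against $\eta$ gives
\[
\int_0^T\eta E_k+\int_{Q_T}w\,\SSS_k\nabla u_k:\nabla u_k
\le(E_k^0+\eps_k)\int_0^T\eta .
\]
The kinetic energy converges by \eqref{eq:mstrong}. The potential energy
converges by Lemma~\ref{lem:pressure}, and by \eqref{eq:structure} its
limit is $\av H=\alpha H_+(\vr_+)+(1-\alpha)H_-(\vr_-)$.

For a matrix $B$ with entries in $\fS$, the nonnegativity and symmetry of
$\SSS_k$ imply
\[
\SSS_k\nabla u_k:\nabla u_k\ge2\,\SSS_k\nabla u_k:B_k-\SSS_kB_k:B_k .
\]
Let $k\to\infty$, and then let $B\to G$ in $L^2(Y)$. Using
\eqref{eq:structure}, we obtain
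\[
\liminf_k\int_{Q_T}w\,\SSS_k\nabla u_k:\nabla u_k
\ge\int_{Q_T}w\av{\SSS G:G}=\int_{Q_T}w\,\mathfrak D .
\]
Since $\eta$ is arbitrary, Definition~\ref{def:macro}(d) follows.
Theorem~\ref{thm:main} is proved. \hfill$\square$

\section{Construction of solutions}\label{sec:exist}

We construct $\eps$-solutions with bounded $\diver u$. Such a bound was
built into the constitutive law in \c 
\cite{FLM}; here it is only a regularization. On short time intervals we
freeze the pressure and the viscosities along the flow. No compactness of
the density is then needed at this stage.

\begin{lemma}\label{lem:approx}
Let the partition be binary, and let $\vr^0_\pm$ be bounded above and
away from zero. For every $\eps>0$ there is an $\eps$-solution with the
data \eqref{eq:data}.
\end{lemma}

\begin{proof}
Fix $\beta>0$, and divide $[0,T]$ into intervals $[t_i,t_{i+1}]$ of
length $\theta$.

\emph{One interval.} Suppose that at time $t_i$ we are given a binary
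label $s_i$, a density $\vr_i$ bounded above and away from zero, and a
momentum $m_i\in L^2$. For a velocity $u$, let
\[
\DD_u\vr=0,\qquad \dot s=0,\qquad \dot\zeta=0,\qquad
(\vr,s,\zeta)|_{t=t_i}=(\vr_i,s_i,\vr_i),
\]
and put $\tilde p=p(s,\zeta)$ and $\tilde\SSS=\SSS(s,\zeta)$.

Let $X_J$ be the space of trigonometric vector polynomials of degree at
most $J$. Choose $\ell=\ell(J)\ge2$ so large that
$\|\diver v\|_{L^\infty}\le2\|\diver v\|_{L^\ell}$ on $X_J$. Put
$\Lambda=\|\diver u\|_{L^\ell}$. We look for $u(t)\in X_J$ such that, for
all $v\in X_J$,
\[
\frac d{dt}\int\vr u\cdot v
=\int\bigl(\vr u\otimes u+\tilde p\Id-\tilde\SSS\nabla u\bigr):\nabla v
-\beta\Lambda^{2-\ell}\int|\diver u|^{\ell-2}\diver u\,\diver v,
\]
and $\int\vr u\cdot v=\int m_i\cdot v$ at $t=t_i$. The last term is the
derivative of $\frac\beta2\|\diver u\|_{L^\ell}^2$. It is continuous in
$u$ and bounded by $\beta\Lambda\|\diver v\|_{L^\infty}$. The transport
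equations are solved by characteristics, and Schauder's theorem gives a
local solution. It satisfies
\begin{equation}\label{eq:kin}
\frac d{dt}\int\tfrac12\vr|u|^2+\int\tilde\SSS\nabla u:\nabla u
+\beta\Lambda^2=\int\tilde p\diver u .
\end{equation}
Since $\tilde p$ is bounded, this controls $\Lambda$ in $L^2$, and hence
$\vr$ from above and below, uniformly in $J$. The solution therefore
exists on the whole interval, and it is bounded in
$L^\infty_tL^2_x\cap L^2_tH^1_x$.

Let $J\to\infty$, and denote weak limits by the same letters. We have
$\|\diver u(t)\|_{L^\infty}\le2\Lambda(t)$. Bounded solutions of the
limiting continuity and transport equations are thus unique and
renormalized \cite{DL}. For every continuous $b$, the sequence
$\vr_J\,b(s_J,\zeta_J)$ converges weakly to a solution of the continuity
equation. By uniqueness this limit is $\vr\,b(s,\zeta)$, where $s,\zeta$
solve the limiting transport equations. Since $\vr_J$ is bounded below,
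$s_J$ and $\zeta_J$ converge strongly. So do $\tilde p_J$ and
$\tilde\SSS_J$.

The momenta converge in $C_{\rm weak}([t_i,t_{i+1}];L^2)$, which
identifies the convective term. The limit satisfies the momentum equation
with $\tilde p,\tilde\SSS$, up to an error at most
$\beta\int\Lambda\|\diver\phi\|_{L^\infty}\,dt$. By lower
semicontinuity, the integrated form of \eqref{eq:kin} holds as an
inequality at every time. Moreover,
\begin{equation}\label{eq:frozen}
|\log(\vr/\zeta)|\le d(t):=2\int_{t_i}^t\Lambda,\qquad
d(t)^2\le4\theta\int_{t_i}^t\Lambda^2 .
\end{equation}
The values at $t_{i+1}$ are admissible data for the next interval.

\emph{The energy.} Add to the kinetic inequality the identity
$\frac d{dt}\int H(s,\vr)=-\int p(s,\vr)\diver u$. This gives
\[
E(t)+\int_{t_i}^t\!\!\int\tilde\SSS\nabla u:\nabla u
+\beta\int_{t_i}^t\Lambda^2
\le E(t_i)+\int_{t_i}^t\!\!\int(\tilde p-p(s,\vr))\diver u .
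\]
Assume inductively that $E(t_i)\le E^0$. As long as $d\le1$,
\eqref{eq:frozen} gives $|\tilde p-p(s,\vr)|\le Cd\,\tilde p$ and
$\int\tilde p\le CE^0$. The last integral is then at most
$CE^0\theta\int_{t_i}^t\Lambda^2$. For small $\theta$ it is absorbed by
half of the $\beta$-term, and we obtain $d^2\le8\theta E^0/\beta\le1/4$.
By continuity of $d$, these bounds hold on the whole interval. Summing
over the intervals,
\[
E(t)+\int_0^t\!\!\int\tilde\SSS\nabla u:\nabla u
+\frac\beta2\int_0^t\Lambda^2\le E^0 .
\]

\emph{Choice of the parameters.} First choose $\beta$ so that
$\beta\int_0^T\Lambda\le(2\beta TE^0)^{1/2}\le\eps$. The density is then
bounded above independently of $\theta$, and
$\mu_0\|\nabla u\|_{L^2(Q_T)}^2\le E^0$. By \eqref{eq:frozen}, the
differences $\tilde p-p(s,\vr)$ and $\tilde\SSS-\SSS(s,\vr)$ tend to zero
uniformly as $\theta\to0$. For small $\theta$, the triple
$(s\vr,(1-s)\vr,u)$ is therefore an $\eps$-solution.
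\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Let $\chi$ be binary. Apply Lemma~\ref{lem:approx} with $\eps_k=1/k$ and
$\vr^0_{\pm,k}=\min\{k,\max\{1/k,\vr^0_\pm\}\}$. The constant sequence
$\chi_k=\chi$ is layered, with $\alpha^0=\chi$ and any $N^0$. So
Theorem~\ref{thm:main} applies.

The trace of \eqref{eq:weakN} is $\DD_U\kappa=0$, with zero datum. Hence
$RQ=0$. As shown in the proof of \eqref{eq:structure},
$\alpha=\mathbf 1_{\{R>0\}}$ on $\{\brho>0\}$. There, and by
\eqref{eq:vacuum} also on $\{\brho=0\}$, the quantities $\Sigma$ and
$\mathfrak D$ and the potential energy reduce to their mesoscopic
expressions. Thus $(R,Q,U)$ is a weak solution of \eqref{eq:meso}.

The second assertion follows by applying Theorem~\ref{thm:main} to these
solutions, with the partitions of Lemma~\ref{lem:examples}(ii).
\end{proof}

\end{document}
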